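\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\E{\mathbb{E}}\def\P{\mathbb{P}}
\def\x{\mathbf{x}}\def\y{\mathbf{y}}\def\g{\mathbf{g}}
\def\cZ{\mathcal{Z}}\def\cV{\mathcal{V}}\def\cW{\mathcal{W}}
\def\cL{\mathcal{L}}\def\cH{\mathcal{H}}\def\sF{\mathscr{F}}
\def\sG{\mathsf{G}}\def\sH{\mathsf{H}}
\def\OO{\mathrm{O}}\def\UU{\mathrm{U}}\def\SU{\mathrm{SU}}
\def\Tr{\operatorname{Tr}}\def\Log{\operatorname{Log}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\op{\mathrm{op}}\def\eps{\varepsilon}
\def\<{\langle}\def\>{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
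\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Universality for Gram--Schmidt matrices]{Local eigenvalue universality for
Gram--Schmidt random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the orthogonal matrix $Q$ obtained by Gram--Schmidt orthogonalization of
independent centered vectors $\x_1,\dots,\x_N\in\R^N$. For standard Gaussian vectors, $Q$
is Haar distributed. We prove that its local eigenvalue statistics are universal. If the
vectors have a common well-conditioned covariance and their quadratic forms concentrate,
then every arc contains its proportional share of eigenvalues up to an error $N^\eps$, and
at every fixed angle the rescaled eigenvalues have the same limit as for Haar measure: the
sine process in the bulk, and the orthogonal Katz--Sarnak process at $\pm1$. No symmetry,
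density, or independence of coordinates is required. The result covers random sign
matrices, correlated Gaussian vectors, and log-concave vectors, and it extends to the
unitary group.

The proof reveals one column at a time and follows the scattering matrix of the partial
frame. A weighted energy estimate shows that this matrix varies slowly at the scale of the
eigenvalue spacing. A contraction estimate for tensors shows that the last columns are
asymptotically Haar. In the bulk, we upgrade the resulting orthogonal invariance to special
unitary invariance.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The problem}

Let $X=[\x_1,\dots,\x_N]\in\R^{N\times N}$ have independent centered columns, and let
\begin{equation}\label{eq:QR}
 X=QR,\qquad Q=[q_1,\dots,q_N]\in\OO(N),
\end{equation}
be its Gram--Schmidt factorization, so that $R$ is upper triangular with nonnegative
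diagonal. If the entries of $X$ are independent standard Gaussian variables, then $Q$ is
Haar distributed. This is the usual way to sample from the classical compact groups
\cite{Ste,Mez}. The eigenvalues of a Haar matrix are described by determinantal formulas.
After rescaling, they converge to the sine process near any nonreal point of the circle,
and to a different process near $\pm1$ \cite{KS,Mec}.

For Hermitian matrices, the Wigner--Dyson--Mehta universality theorem says that the local
statistics of the Gaussian ensembles persist when the Gaussian entries are replaced by other
independent entries \cite{TV11,EY}. The entries of an orthogonal matrix cannot be
independent, but the input of \eqref{eq:QR} can be. The matrices $Q$ are therefore natural
analogues of Wigner matrices on the orthogonal group.

Their law may be far from Haar measure. If $X$ has random sign entries, then $Q$ takes
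finitely many values and its first column is a vertex of a cube. Their spectrum is also
sensitive to the details of the construction. Standard numerical routines compute the same
columns up to data-dependent signs or phases, and this change alone visibly distorts the
eigenvalue density, even for Gaussian input \cite{ER,Mez}. Finally, $q_k$ is a nonlinear
function of $k$ columns of $X$, so the resolvent expansions in individual entries used for
Wigner matrices do not directly apply.

We are led to the universality question for these groups: \emph{does orthogonalizing a
non-Gaussian random matrix produce the local eigenvalue statistics of Haar measure?}

\subsection{Main contributions}

We show that it does, and that the coordinates within a column need not be independent.
The precise statements are Theorems~\ref{thm:rigidity}--\ref{thm:complex}.

\begin{theorem}[Universality (informal)]
Let the columns be independent and centered, with a common covariance $\Sigma$ of bounded
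condition number. Suppose that $\x_i^\top A\x_i$ fluctuates on a scale at most
$N^{o(1)}\|A\|_F$ for every deterministic $A$. Then the eigenvalues of $Q$ are rigid on the
scale $N^{-1+o(1)}$, and their local statistics at every fixed angle are asymptotically
those of a Haar orthogonal matrix.
\end{theorem}

We do not average over the angle, match any moments, or assume that the law of $X$ is
invariant under any group. The columns may be discrete and may have different laws. To our
knowledge, the local statistics of $Q$ were previously known only when $Q$ is exactly Haar.
In particular, the theorem appears to be new for sign matrices and for Gaussian columns with
nonscalar covariance.

\subsection{Technical contribution}

When $n$ columns remain to be revealed, the past enters the eigenvalue equation through an
$n\times n$ unitary matrix $S(z)$, the scattering matrix of the partial frame. Apart from a
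scalar factor, the characteristic polynomial is $\det(I-S(z)V)$, where $V\in\OO(n)$ encodes
the remaining columns. We let $N\to\infty$ first and $n\to\infty$ afterwards. The proof has
three ingredients.

First, $S(z)$ varies on the scale $1/N$ nearly as the scalar $z^{N/n}$ does. Each new column
changes $S$ by a rank-one Schur complement. A direct Gr\"onwall bound for this recursion
loses a power of $N/n$. We avoid the loss by giving slightly more weight to the coordinates
that are about to be removed, which creates a dissipative term (Lemma~\ref{lem:energy}).

Second, $V$ is asymptotically Haar. Without independent coordinates, there is no central
limit theorem for the projection of a column onto a given delocalized subspace. We show
instead that each column shrinks the restriction of any fixed tensor to the remaining
subspace at the same rate as a uniformly random direction would (Lemma~\ref{lem:tensor}).
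Applied to the moment tensors of the last columns, this makes their projections Gaussian.

Third, in the bulk $S$ is complex while $V$ is real, so $SV$ is not Haar distributed on a
group. We prove that $S$ stays away from the real matrices. We deduce that, after a random
change of basis, the limiting law of $SV$ is invariant under unitary conjugation. Together
with invariance under multiplication by $\OO(n)$, this forces invariance under
multiplication by $\SU(n)$ (Proposition~\ref{prop:SU}).

\subsection{Related work}

\emph{Random matrices on the circle.}
Bulk universality for conjugation-invariant unitary matrix models was proved by Poplavskyi
\cite{Pop} using orthogonal polynomials. Adhikari and Landon \cite{AL} proved rigidity for
unitary Brownian motion. Both models are invariant under conjugation, which ours is not.
For Gaussian input, Jiang \cite{Jia} used \eqref{eq:QR} to approximate entries of Haar
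matrices.

\emph{Recursive descriptions and scattering matrices.}
Building a Haar matrix one vector at a time leads to the matrix models of Killip and Nenciu
\cite{KN}, the product formula for the characteristic polynomial of Bourgade, Hughes,
Nikeghbali, and Yor \cite{BHNY}, and the virtual isometries of \cite{BNN}. The scalar factor
in our determinant identity is a martingale version of that product formula. The matrix
$S(z)$ is a characteristic function in the sense of \cite{SNF}. Recovering a spectrum from
the eigenphases of a scattering matrix is an idea from quantum chaos \cite{Bog,DS}. Our
weighted estimate is a discrete, stochastic relative of Kato smoothing \cite{Kat}.

\emph{Normal spaces.}
Tao and Vu \cite{TV10} proved universality of the least singular value by projecting the
last few vectors onto the normal space of the others and showing that the projections are
nearly Gaussian. Nguyen and Vu \cite{NV} studied the normal vector itself. We use the same
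reduction. Their arguments require independent entries, and Lemma~\ref{lem:tensor} replaces
their Berry--Esseen step. Its initial input is the computation behind the Gaussianity of
typical marginals \cite{DF}.

\emph{Dependent coordinates.}
Local laws for sample covariance matrices under concentration of quadratic forms were proved
by Fan, Ma, Paquette, and Wang \cite{FMPW} and by Ma and Misiakiewicz \cite{MM}. Our
Assumption~\ref{ass:qf} is the moment form of their hypothesis. As in \cite{MM}, we treat
each column as a whole: a Schur complement exposes it only through linear and quadratic
forms, and conditional centering cancels the leading terms.

\subsection{Organization}

Section~\ref{sec:main} contains the assumptions, the main theorems, and examples.
Section~\ref{sec:prelim} sets up the scattering matrix. Section~\ref{sec:slow} proves that it
varies slowly, and Section~\ref{sec:nonreal} that it is not real in the bulk.
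Section~\ref{sec:SU} derives special unitary invariance, and Section~\ref{sec:proof} proves
the main theorems. The estimates on the Gram--Schmidt vectors themselves are proved in
Section~\ref{sec:columns}, which is independent of Sections~\ref{sec:slow}--\ref{sec:proof}.

\section{Model and main results}\label{sec:main}

\subsection{Notation}

We write $A^\top$ for the transpose and $A^*$ for the adjoint. The operator, Frobenius, and
trace norms are $\|A\|_\op$, $\|A\|_F$, and $\|A\|_1$. The standard basis is
$e_1,\dots,e_N$, and $\Log$ is the principal logarithm. The symbols $O_\P$ and $o_\P$ refer
to bounds in probability. The constants $c,C>0$ do not depend on $N$ or on the step of any
recursion.

Let $\cW_k=\operatorname{span}(q_1,\dots,q_k)^\perp$, with orthogonal projection $\Pi_k$.
The Gram--Schmidt vectors are
\[
 q_{k+1}=\Pi_k\x_{k+1}/\|\Pi_k\x_{k+1}\|.
\]
If the denominator vanishes, we choose a unit vector in $\cW_k$ by any measurable rule
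depending on $\x_1,\dots,\x_{k+1}$.

\subsection{Assumptions}

\begin{assumption}[Covariance]\label{ass:cov}
The vectors $\x_1,\dots,\x_N\in\R^N$ are independent, $\E\x_i=0$, and
$\E\x_i\x_i^\top=\Sigma$ with $cI\preceq\Sigma\preceq CI$.
\end{assumption}

\begin{assumption}[Quadratic forms]\label{ass:qf}
For all $p\ge1$ and $\eps>0$ there is a constant $C_{p,\eps}$ such that, for every $i$ and
every $A\in\R^{N\times N}$,
\[
 \|\x_i^\top A\x_i-\Tr\Sigma A\|_{L^p}\le C_{p,\eps}N^\eps\|A\|_F .
\]
\end{assumption}

\subsection{The limiting processes}

Put $\mathsf S(s)=\sin(\pi s)/(\pi s)$. The sine process $\Xi^{\rm sin}$ is the determinantal
process on $\R$ with kernel $\mathsf S(s-s')$. Let $\Xi^\pm$ be the determinantal processes
on $(0,\infty)$ with kernels $\mathsf S(s-s')\pm\mathsf S(s+s')$. The orthogonal process
$\Xi^{\rm O}$ is the equal mixture of $\Xi^+\cup(-\Xi^+)$ and
$\{0\}\cup\Xi^-\cup(-\Xi^-)$.

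For an $N\times N$ unitary matrix $U$ and $\theta\in\R$, write the eigenvalues as
$e^{i\theta_j}$ with $\theta_j\in(\theta-\pi,\theta+\pi]$, and set
\[
 \Xi_{U,\theta}=\sum_{j=1}^N\delta_{N(\theta_j-\theta)/(2\pi)} .
\]
Convergence of point processes means convergence in law for the vague topology. We recall
the following facts \cite{KS}, \cite[Chapter~3]{Mec}. For Haar measure on $\UU(N)$,
$\Xi_{U,\theta}\to\Xi^{\rm sin}$. For Haar measure on $\OO(N)$, the limit is $\Xi^{\rm sin}$
if $0<\theta<\pi$ and $\Xi^{\rm O}$ if $\theta\in\{0,\pi\}$. In both cases, an arc of length
$2\pi/N$ contains $O(1)$ eigenvalues in expectation.

\subsection{Main theorems}

Let $\mathcal N(J)$ be the number of eigenvalues of $Q$ in an arc $J$ of length $|J|$.

\begin{theorem}[Rigidity]\label{thm:rigidity}
Under Assumptions~\ref{ass:cov} and~\ref{ass:qf}, for all $\eps,D>0$,
\[
 \P\Big(\sup_J\Big|\mathcal N(J)-\frac{N|J|}{2\pi}\Big|>N^\eps\Big)\le C_{\eps,D}N^{-D}.
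\]
\end{theorem}

\begin{theorem}[Local universality]\label{thm:main}
Under Assumptions~\ref{ass:cov} and~\ref{ass:qf}, for every fixed $\theta\in[0,\pi]$,
\[
 \Xi_{Q,\theta}\longrightarrow
 \begin{cases}\Xi^{\rm sin},&0<\theta<\pi,\\ \Xi^{\rm O},&\theta\in\{0,\pi\}.\end{cases}
\]
\end{theorem}

\begin{theorem}[Complex columns]\label{thm:complex}
Let $\x_1,\dots,\x_N\in\C^N$. Suppose that, as vectors in $\R^{2N}$, they satisfy
Assumptions~\ref{ass:cov} and~\ref{ass:qf}, and that their covariance commutes with
multiplication by $i$. Let $Q\in\UU(N)$ be their Gram--Schmidt matrix over $\C$. Then the
conclusion of Theorem~\ref{thm:rigidity} holds, and $\Xi_{Q,\theta}\to\Xi^{\rm sin}$ for
every fixed $\theta$.
\end{theorem}

\subsection{Discussion and examples}

In each example, $\Sigma$ is assumed to be as in Assumption~\ref{ass:cov}.

\begin{example}[Independent coordinates]
Let $\x_i=\Sigma^{1/2}\y_i$, where the coordinates of the $\y_i$ are independent and centered,
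with variance one and uniformly bounded moments of every order. They need not be identically
distributed. Assumption~\ref{ass:qf} is then the classical moment bound for quadratic forms
\cite[Chapter~7]{EY}. This includes sign matrices and Gaussian columns.
\end{example}

\begin{example}[Dependent coordinates]
Assumption~\ref{ass:qf} holds for centered log-concave columns by \cite[Lemma~3.3]{BX} and
the moment bounds for their norms. It also holds for centered columns with dimension-free
convex concentration, by the Hanson--Wright inequality of \cite{Ada}. Thus our theorems
apply to uniform points in a centered convex body, and to centered Lipschitz images of
Gaussian vectors.
\end{example}

\begin{example}[Triangular changes of variables]
An invertible $X$ has the same Gram--Schmidt matrix as $XR'$, for any upper triangular $R'$
with positive diagonal, even a random one. Hence one may multiply the columns by arbitrary
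positive random scalars, or replace them by the positions $\x_1+\dots+\x_k$ of a random walk.
\end{example}

\medskip\noindent\emph{Open problems.}
Our proof of Theorem~\ref{thm:main} uses compactness. It gives no rate, and we do not prove
convergence of the correlation functions. We also do not treat ill-conditioned or
column-dependent covariances. Finally, the polar factor $X(X^\top X)^{-1/2}$ is not adapted
to the order of the columns, and our method does not apply to it.

\section{Notation and preliminaries}\label{sec:prelim}

The columns are real until Section~\ref{sec:complex}. At step $k$ we always write $m=N-k$,
and \emph{level $n$} means the step $k=N-n$.

\subsection{The scattering matrix}

Let $Q$ be any orthogonal matrix. Let $P_k$ be the projection onto
$\cV_k=\operatorname{span}(e_{k+1},\dots,e_N)$, and let $A_k=Q(I-P_k)$. Real spaces are
complexified without change of notation. For $|z|<1$ define
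\[
 F_k(z)=P_k(I-zA_k)^{-1},\qquad S_k(z)=zF_k(z)|_{\cW_k},\qquad U_k(z)=S_k(z)\,Q|_{\cV_k}.
\]
Thus $F_k:\C^N\to\cV_k$ and $S_k:\cW_k\to\cV_k$ depend only on $q_1,\dots,q_k$, and $U_k$ acts
on $\cV_k$. We regard $S_k$ as an $m\times m$ matrix by choosing a real orthonormal basis of
$\cW_k$ that depends only on these columns. For the step from $k$ to $k+1$, put
\[
 e=e_{k+1},\quad q=q_{k+1},\quad v=S_kq,\quad \xi=\xi_k(z)=e^\top v,\quad
 t=\frac{v}{1-\xi},\quad L=P_{k+1}(I+te^\top).
\]
A prime indicates evaluation at a second point $z'$.

\begin{lemma}[Schur complement identities]\label{lem:schur}
For $|z|,|z'|<1$,
\begin{gather}
 I-S_kS_k'^*=(1-z\bar z')F_kF_k'^*,\label{eq:kernel}\\
 F_k=(I-U_k)P_k(I-zQ)^{-1},\qquad F_kP_k=P_k,\qquad F_{k+1}=LF_k,\label{eq:F}\\
 \det(I-zQ)=\det(I-U_k)\prod_{j<k}(1-\xi_j).\label{eq:det}
\end{gather}
The functions $F_k,S_k,U_k$ extend continuously to $|z|=1$, where $S_k$ and $U_k$ are unitary.
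\end{lemma}

\begin{proof}
Drop the index $k$. Since $AP=0$, we have $FP=P$. Also $zFA=F-P$ and $\Pi=I-AA^*$. Hence
\[
 SS'^*=z\bar z'FF'^*-(F-P)(F'-P)^*=P-(1-z\bar z')FF'^*.
\]
Next, $F(I-zQ)=P-zFQP=(I-U)P$. Since $A_{k+1}=A_k+qe^\top$, the Sherman--Morrison formula
gives $F_{k+1}=LF_k$ and $\det(I-zA_{k+1})=(1-\xi)\det(I-zA_k)$. Together with
$\det(I-zQ)=\det(I-zA)\det(I-U)$, this proves \eqref{eq:det}. Finally, $F$ is rational, and
\eqref{eq:kernel} gives $\|F\|_\op^2\le(1-|z|^2)^{-1}$. So $F$ has no pole on the circle, and
\eqref{eq:kernel} shows that $S$ is unitary there.
\end{proof}

\begin{lemma}[One-column increments]\label{lem:increments}
Let $|z|=|z'|=1$ and $\xi,\xi'\ne1$. Then, on $\cV_k$,
\begin{equation}\label{eq:LL}
 L'^*L=I+te^\top+et'^*-\gamma\, ee^\top,\qquad
 \gamma=\frac{1-v'^*v}{(1-\xi)(1-\bar\xi')},
\end{equation}
and $\gamma=0$ if $z=z'$. Consequently, for every operator $\Gamma$ on $\cV_k$,
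\begin{align}
 \Tr L\Gamma L'^*-\Tr\Gamma&=e^\top\Gamma t+t'^*\Gamma e-\gamma\,e^\top\Gamma e,
 \label{eq:trace}\\
 \|L\Gamma L'^*\|_F^2-\|\Gamma\|_F^2&=2\Re\big[e^\top\Gamma\Gamma^*t+e^\top\Gamma^*\Gamma t'
 +(e^\top\Gamma t')(e^\top\Gamma^*t)+(e^\top\Gamma e)(t'^*\Gamma^*t)\big].\label{eq:frob}
\end{align}
\end{lemma}

\begin{proof}
Expand $(I+et'^*)(I-ee^\top)(I+te^\top)$ and use $1+e^\top t=(1-\xi)^{-1}$. If $z=z'$, then
$v^*v=1$. The left sides of \eqref{eq:trace} and \eqref{eq:frob} are computed from
$\Tr\Gamma L'^*L$ and $\Tr\Gamma^*L^*L\Gamma L'^*L'$.
\end{proof}

For a contraction $U$ without the eigenvalue $1$, put $\phi(U)=\Im\Tr\Log(I-U)$. This is a
continuous function, bounded by $\pi/2$ times the dimension. Put also
$\Lambda_k(z)=\sum_{j<k}\Log(1-\xi_j(z))$. In the open disc, \eqref{eq:det} gives
$\phi(zQ)=\Im\Lambda_k(z)+\phi(U_k(z))$, since both sides are continuous and vanish at $0$.

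Fix $\theta$ and let $z(s)=e^{i(\theta+2\pi s/N)}$. The zeros of $\det(I-zQ)$ are the
eigenvalues of $Q^*$, which in the real case are those of $Q$. The function
$\alpha\mapsto\Im\Log(1-e^{i\alpha})$ has slope $1/2$ and jumps by $-\pi$ at multiples of
$2\pi$. We obtain the counting formula
\begin{equation}\label{eq:count}
 \Xi_{Q^*,\theta}((s,s'])=s'-s-\frac1\pi\Big[\Im\Lambda_k(z)+\phi(U_k(z))\Big]_{z=z(s)}^{z=z(s')}
\end{equation}
for $-N/2<s<s'<N/2$, provided that no factor in \eqref{eq:det} vanishes at the endpoints. In
general it holds with the bracket read as a radial limit, if eigenvalues at the endpoints are
given weight $1/2$.

\subsection{Admissible matrices}

Let $Q$ be a random orthogonal matrix whose columns are adapted to a filtration $(\sF_k)$.
Write $\E_k=\E[\,\cdot\mid\sF_k]$, and define, on $\cW_k$,
\[
 H_k=\E_k\,qq^\top,\qquad \sigma_k=\sqrt m\,\|H_k-m^{-1}I\|_F .
\]

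\begin{defi}\label{def:adm}
Fix a constant $C_0\ge 1$. Step $k$ is \emph{good} if
\[
 \|H_k\|_\op\le\frac{C_0}m,\qquad \|\E_kq\|\le C_0m^{-9/10},\qquad
 \sup_{\|u\|=1}\E_k|\<u,q\>|^4\le C_0m^{-19/10}.
\]
We call $Q$ \emph{admissible} if the following hold as $N\to\infty$.
\begin{itemize}
\item[(A1)] All steps are good with probability $1-o(1)$.
\item[(A2)] For each $\eps>0$ there is $C_\eps$ such that, uniformly in $\mu\in(0,1)$,
\[
 \P(\sigma_k>\eps\text{ for some $k$ with }C_\eps\le m\le\mu N)\le C_\eps\mu+o(1).
\]
\end{itemize}
\end{defi}

The following proposition contains all the information on the columns that is needed for
Theorem~\ref{thm:main}. It is proved in Section~\ref{sec:columns}.

\begin{proposition}[The Gram--Schmidt vectors]\label{prop:columns}
Under Assumptions~\ref{ass:cov} and~\ref{ass:qf}, the Gram--Schmidt matrix is admissible for
$\sF_k=\sigma(\x_1,\dots,\x_k)$. Moreover, fix $M$, and let $B$ be an $\sF_{N-M}$-measurable
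orthonormal basis of $\cW_{N-M}$. Then the conditional law of
$V=B^\top[q_{N-M+1},\dots,q_N]$ given $\sF_{N-M}$ converges weakly, in probability, to Haar
measure on $\OO(M)$.
\end{proposition}

We use two modifications of $Q$. The matrix $Q^{(M)}$ is obtained by replacing $V$ by an
independent Haar matrix. Next, let $O$ fix $e_1,\dots,e_{N-M}$ and act on $\cV_{N-M}$ as a
further independent Haar orthogonal matrix, and put
\begin{equation}\label{eq:hatQ}
 \widehat Q=O^\top Q^{(M)}O .
\end{equation}
The first $N-M$ columns of $\widehat Q$ are the $O^\top q_j$, and given these and $O$, the
others form a uniformly random completion. Definition~\ref{def:adm} is rotation invariant,
and uniformly random steps are good with $\sigma_k=0$. Hence $Q^{(M)}$ and $\widehat Q$ are
admissible, uniformly in $M$. For $\widehat Q$ we include $O$ in $\sF_0$.

From now on we fix $\theta$ and nonzero real numbers $s_1<\dots<s_r$. We put $s_0=0$,
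$z_j=z(s_j)$, and $\cZ=\{z_0,\dots,z_r\}$. Constants may depend on these choices. A statement
at level $n$ holds \emph{with high probability} if it fails with probability at most
$a_n+b_N$, where $a_n\to0$ and $b_N\to0$.

Let $\chi=\chi_k$ be the indicator that step $k$ is good and $|\xi_k(z)|\le1/2$ for all
$z\in\cZ$. Put $\Theta_k=\chi_0\cdots\chi_{k-1}$. At a good step, Markov's inequality gives
$\E_k(1-\chi)\le Cm^{-19/10}$. Hence $\Theta_{N-n}=1$ with high probability. Since $S_k$ is
unitary and $t=v+\xi t$, we have, for $z\in\cZ$ and any $\sF_k$-measurable unit vector $u$,
\begin{equation}\label{eq:basic}
 \chi\|t\|\le2,\qquad \E_k\chi|u^*t|^2\le\frac Cm,\qquad
 \|\E_k\chi q\|+\|\E_k\chi t\|\le Cm^{-9/10}.
\end{equation}
These bounds also hold at the other steps, where $\chi=0$.

\section{Slow variation of the scattering matrix}\label{sec:slow}

In this section $Q$ is admissible, and only (A1) is used. Write $T=F_kF_k^*$. Let $\omega$ be
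the diagonal matrix with entries $\omega_a=2-(N-a+1)^{-1/10}\in[1,2]$, and define
\[
 \Omega_k=1+\frac1N\sum_{z\in\cZ}\Tr F_k^*\omega F_k,\qquad
 D_k=\frac1N\sum_{z\in\cZ}e_{k+1}^\top Te_{k+1}.
\]
Then $D_k\le\Omega_k$ and $\Omega_0\le C$. For $z,z'\in\cZ$ we have
\begin{equation}\label{eq:rows}
 \|F_kF_k'^*\|_1\le N\Omega_k,\qquad |e^\top F_kF_k'^*e|\le ND_k,\qquad
 \|F_kF_k'^*e\|^2\le N^2D_k\Omega_k .
\end{equation}

\begin{lemma}[Weighted energy estimate]\label{lem:energy}
There is a constant $n_0$ such that
\[
 \max_{k\le N-n_0}\E\,\Theta_k\Omega_k^2+\sum_{k<N-n_0}m^{-1/10}\,\E\,\Theta_kD_k\Omega_k\le C .
\]
\end{lemma}

\begin{proof}
On $\cV_k$ write $\omega=\omega_{k+1}I-d$. Then $0\preceq d\preceq I$ and $de=0$, so
$L^*dL=(I+et^*)d(I+te^\top)$. By \eqref{eq:LL},
\[
 L^*\omega L=\omega+\omega te^\top+et^*\omega-(t^*dt)\,ee^\top .
\]
Omitting the index $k$, we find that on $\{\chi=1\}$ we have $\Omega_{k+1}=\Omega+a-b$, where
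\[
 a=\frac2N\sum_{z\in\cZ}\Re e^\top T\omega t,\qquad
 b=\frac1N\sum_{z\in\cZ}(t^*dt)\,e^\top Te\in[0,4D].
\]
By \eqref{eq:basic} and \eqref{eq:rows},
\[
 |\E_k\chi a|\le Cm^{-9/10}(D\Omega)^{1/2},\qquad \E_k\chi a^2\le CD\Omega/m,\qquad
 \E_k\chi|a|b\le CD\Omega m^{-1/2}.
\]
At a good step, each coordinate of the unit vector $v$ has second moment at most $C_0/m$. For
large $m$, the first $\lceil m/(4C_0)\rceil$ coordinates of $\cV_k$ therefore carry expected
mass at most $1/2$. On all the others, the entries of $d$ are at least $cm^{-1/10}$. Hence
$\E_k\chi b\ge cm^{-1/10}D$.

Since $0\le b\le\Omega+a$, we have $(\Omega+a-b)^2\le(\Omega+a)^2-b(\Omega+a)$. For $m>n_0$,
with a smaller $c$, it follows that
\begin{align*}
 \E_k\chi\Omega_{k+1}^2&\le\Omega^2+Cm^{-9/10}\Omega(D\Omega)^{1/2}-2cm^{-1/10}D\Omega\\
 &\le(1+Cm^{-17/10})\Omega^2-cm^{-1/10}D\Omega .
\end{align*}
If the step is not good, the left side vanishes, and the final inequality still holds when
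$c\le1$. Multiply by $\Theta_k$, take expectations, and iterate. The product of the factors
$1+Cm^{-17/10}$ is bounded.
\end{proof}

\begin{proposition}[Slow variation]\label{prop:slow}
At level $n$, define
\[
 \Delta_j=e^{-2\pi is_j/n}U_k(z_j)U_k(z_0)^*-I=e^{-2\pi is_j/n}S_k(z_j)S_k(z_0)^*-I .
\]
With high probability, $\Theta_k=1$ and, for every $j$,
\[
 |\Lambda_k(z_j)-\Lambda_k(z_0)|+|\Tr\Delta_j|+\|\Delta_j\|_F\le Cn^{-1/10}.
\]
\end{proposition}

\begin{proof}
We may assume $n\ge n_0$. Put $\rho_k=m^{-9/10}\Omega_k(D_k\Omega_k)^{1/2}\ge D_k\Omega_k/m$.
Lemma~\ref{lem:energy} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:sum}
 \sum_{k<N-n}\E\,\Theta_k\rho_k\le Cn^{-1/3},\qquad
 \sum_{k<N-n}\E\,\Theta_kD_k\Omega_k/m\le Cn^{-9/10}.
\end{equation}
Call $\sF_{k+1}$-measurable increments $\delta_k$ \emph{negligible} if
$\E|\sum_{k<N-n}\Theta_{k+1}\delta_k|\le Cn^{-1/3}$. By \eqref{eq:sum} and orthogonality of
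martingale differences, each of the following conditions is sufficient:
\[
 \text{(i)}\ \ \E_k\chi|\delta_k|\le C\rho_k;\qquad
 \text{(ii)}\ \ |\E_k\chi\delta_k|\le C\rho_k\ \text{ and }\
 \E_k\chi|\delta_k|^2\le CD_k\Omega_k/m .
\]
Fix $z,z'\in\cZ$, so that $|1-z\bar z'|\le C/N$.

\emph{The scalar factor.} By \eqref{eq:kernel} and \eqref{eq:rows},
$\|e^\top(S-S')\|^2=2\Re e^\top(I-SS'^*)e\le CD_k$. On $\{\chi=1\}$,
\[
 \Log(1-\xi)-\Log(1-\xi')=-e^\top(S-S')q+O\big(|\xi-\xi'|(|\xi|+|\xi'|)\big).
\]
These increments satisfy (ii).

\emph{The trace.} Apply \eqref{eq:trace} to $\Gamma=FF'^*/N$, whose initial trace is $1$. The
first two terms satisfy (ii), by \eqref{eq:basic} and \eqref{eq:rows}. At a good step, the
singular value decomposition gives $\E_k|q^*Aq|\le C_0\|A\|_1/m$ for every $A$. Thus
\[
 \E_k\chi|\gamma|\le C\,\E_k\chi|q^*(I-S'^*S)q|\le\frac Cm\|I-SS'^*\|_1\le\frac{C\Omega_k}m ,
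\]
and the third term satisfies (i).

\emph{The Frobenius norm.} Apply \eqref{eq:frob} to $\Gamma=T/N$ with $z'=z$. By
\eqref{eq:rows}, $\|\Gamma^2e\|\le\Omega_k(D_k\Omega_k)^{1/2}$. By \eqref{eq:basic}, the
conditional expectation of $\chi$ times the increment is at most
$C\rho_k+CD_k\Omega_k/m\le C\rho_k$. Hence, at level $n$,
\[
 \E\,\Theta_k\|T/N\|_F^2\le N^{-1}+Cn^{-1/3}.
\]

Note that $\|FF'^*\|_F^2\le\|T\|_F\|T'\|_F$. By Markov's inequality, with high probability
$\Theta_k=1$ and
\[
 |\Lambda_k(z)-\Lambda_k(z')|+|N^{-1}\Tr FF'^*-1|+N^{-1}\|FF'^*\|_F\le Cn^{-1/10}
\]
for all $z,z'\in\cZ$. Now \eqref{eq:kernel} gives
\[
 \Tr S_k(z_j)S_k(z_0)^*=n+2\pi is_j+O(n^{-1/10}),\qquad
 \|S_k(z_j)S_k(z_0)^*-I\|_F\le Cn^{-1/10}.
\]
Multiplying by $e^{-2\pi is_j/n}$ proves the bounds on $\Delta_j$.
\end{proof}

\section{The scattering matrix is not real in the bulk}\label{sec:nonreal}

A unitary matrix $S$ is real exactly when $SS^\top=I$. This is the case for $S_k(\pm1)$. At
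other angles we have the following lower bound.

\begin{proposition}[Distance from the real matrices]\label{prop:nonreal}
Let $Q$ be admissible and $0<\theta<\pi$. At level $n$, with high probability,
\[
 |\Tr(I-S_k(z)S_k(z')^\top)|\ge n^{3/4}\qquad\text{for all }z,z'\in\cZ .
\]
\end{proposition}

\begin{proof}
Proposition~\ref{prop:slow} gives $\|S_k(z)-S_k(z_0)\|_F\le C$. So it suffices to prove the
lower bound $2n^{3/4}$ for $z=z'=z_0$. Since $S_k(\bar z)=\overline{S_k(z)}$, equation
\eqref{eq:kernel} gives
\[
 Y_k:=I-S_kS_k^\top=(1-z_0^2)F_kF_k^\top,\qquad Y_{k+1}=LY_kL^\top .
\]
Put $\tau_k=\Tr Y_k$ and $y_k=e^\top Y_ke$. Then $|\tau_0|=|1-z_0^2|N$. If $w_a$ is row $a$ of
$S_k$, unitarity gives
\begin{equation}\label{eq:Yfacts}
 \Re(Y_k)_{aa}=2\|\Im w_a\|^2,\qquad |y_k|^2\le2\Re y_k,\qquad
 \|I-S_k^\top S_k\|_F^2=2\Re\tau_k .
\end{equation}

\emph{Step 1: drifts.} For $J\subset\{k+2,\dots,N\}$, with coordinate projection $P_J$, put
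\[
 \delta_{k,J}=\sum_{a\in J}(Y_{k+1}-Y_k)_{aa}=2e^\top Y_kP_Jt+y_k\,t^\top P_Jt .
\]
Then $\chi|\delta_{k,J}|\le C$. At a good step, \eqref{eq:basic} and $t=v+\xi t$ give
\[
 \E_k\chi\delta_{k,J}=y_kh_{k,J}+O(m^{-1/2}),\qquad h_{k,J}=\sum_{a\in J}w_aH_kw_a^\top .
\]
Since $H_k$ is real, \eqref{eq:Yfacts} implies
\begin{equation}\label{eq:hJ}
 |h_{k,J}|\le C|J|/m,\qquad |\Im h_{k,J}|\le C(|J|\,|\tau_k|)^{1/2}/m .
\end{equation}
Taking $J$ maximal and using $\Tr H_k=1$, we also get
\[
 \E_k\chi(\tau_{k+1}-\tau_k)=-y_k\beta_k+O(m^{-1/2}),\qquad
 \beta_k=\Tr H_k(I-S_k^\top S_k).
\]
Since $\|H_k\|_F\le Cm^{-1/2}$, the last identity in \eqref{eq:Yfacts} yields
\begin{equation}\label{eq:beta}
 |\beta_k|\le C(|\tau_k|/m)^{1/2},\qquad
 |\beta_k|\le|\tau_k|/m+\sigma_k(2|\tau_k|/m)^{1/2}.
\end{equation}

\emph{Step 2: one block of steps.} Fix a small $\eps>0$. Divide the steps up to level $n$ into
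consecutive blocks $[k_0,k_1]$, where $m_0=N-k_0$ and
$k_1=\min(k_0+\lceil\eps m_0\rceil,N-n)$. In each block use $J_k=\{k+2,\dots,k_1\}$. The
martingales formed from $\chi\delta_{k,J_k}$ and $\chi(\tau_{k+1}-\tau_k)$ have bounded
increments. By Doob's inequality, they stay below $m_0^{2/3}$ throughout the block, except
with probability $Cm_0^{-1/3}$. These probabilities sum to $O_\eps(n^{-1/3})$. We work on the
event that all these bounds hold and $\Theta_{N-n}=1$.

Suppose that $|\tau_{k_0}|\ge m_0^{3/4}$. Let $\tau^*$ and $\sigma^*$ be the maxima of
$|\tau_k|$ and $\sigma_k$ in the block, and let $Z=\sum_k\Re y_k$, where sums run over
$k_0\le k<k_1$. By \eqref{eq:Yfacts}, $\sum_k|y_k|\le C(\eps m_0Z)^{1/2}$. Moreover,
\[
 \sum_ky_k=\sum_{a=k_0+1}^{k_1}(Y_{k_0})_{aa}+\sum_k\delta_{k,J_k}.
\]
Take real parts. Since all diagonal entries of $Y_{k_0}$ have nonnegative real part,
\eqref{eq:hJ} gives
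\[
 Z\le\tau^*+C\eps Z+C\eps(\tau^*Z)^{1/2}+Cm_0^{2/3}.
\]
For small $\eps$ we obtain $Z\le C\tau^*$, and so $\sum_k|y_k|\le C(\eps m_0\tau^*)^{1/2}$. The
first bound in \eqref{eq:beta} now gives
\[
 \max_k|\tau_k-\tau_{k_0}|\le C\sqrt\eps\,\tau^*+Cm_0^{2/3},
\]
with $C$ independent of $\eps$. We fix $\eps$ so small that, for large $n$, this implies
$\tau^*\le2|\tau_{k_0}|$ and $|\tau_{k_1}|\ge|\tau_{k_0}|/2$.

Put $\alpha_k=|\tau_k|/(N-k)$. We have shown that $\alpha_{k_1}\ge\alpha_{k_0}/2$. The second
bound in \eqref{eq:beta} gives
\[
 |\tau_{k_1}-\tau_{k_0}|\le C|\tau_{k_0}|\big(\alpha_{k_0}^{1/2}+\sigma^*\big)+Cm_0^{2/3}.
\]
There is therefore a constant $\eps'>0$ such that, if $\alpha_{k_0},\sigma^*\le\eps'$ and $n$
is large, the right side is at most $\eps|\tau_{k_0}|$. In that case
$\alpha_{k_1}\ge\alpha_{k_0}$, unless the block is the last one.

\emph{Step 3: iteration.} Let $\mu=1/\log n$. By (A2), with high probability
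$\sigma_k\le\eps'$ whenever $n\le m\le\mu N$. At most $C\log(1/\mu)$ blocks start at a level
above $\mu N$, and each of them at most halves $\alpha$. In the later blocks, except the last,
$\alpha$ either does not decrease or ends above $\eps'/2$. By induction, at the start of every
block,
\[
 \alpha_{k_0}\ge\min(c\mu^C,\eps'/2)\ge4n^{-1/4}
\]
for large $n$. This also verifies the hypothesis of Step 2 at each stage. The last block loses
at most a factor $2$, so $|\tau_{N-n}|\ge2n^{3/4}$.
\end{proof}

\begin{lemma}[Nondegeneracy]\label{lem:nondeg}
Let $S\in\UU(n)$ be nonreal, and let $V$ be Haar distributed on $\OO(n)$. Then $I-SV$ is almost
surely invertible. Its inverse is bounded in probability, uniformly for $S$ in a compact set
of nonreal matrices.
\end{lemma}

\begin{proof}
The symmetric unitary matrix $SS^\top$ is diagonalized by a real orthogonal matrix. Hence
$S=O_1DO_2$, with $O_1,O_2\in\OO(n)$ and $D$ diagonal unitary, and we may assume $S=D$. Some
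entry of $D$ differs from $\pm1$. So each component of $\OO(n)$ contains a diagonal sign
matrix $V$ with $\det(I-DV)\neq0$. This determinant is real analytic in $V$, and thus is
nonzero almost everywhere. Uniformity follows by compactness and continuity of the
determinant.
\end{proof}

\section{From orthogonal to special unitary invariance}\label{sec:SU}

In this section $0<\theta<\pi$ and $M=M_N\to\infty$. Hats refer to the matrix $\widehat Q$ of
\eqref{eq:hatQ}, and $\Theta_k$ is also defined using $\widehat Q$. Quantities without hats
refer to $Q^{(M)}$. We identify $\cV_{N-M}$ with $\C^M$. For $k\ge N-M$, let
\[
 \cL_k(z)=\widehat F_k(z)|_{\cV_{N-M}}.
\]
By \eqref{eq:F}, this is the product of the matrices $\widehat L$ for the steps from $N-M$ to
$k$. Put $\Phi(A)=\|A\|_F^2+|\Tr A|^2$. For $u$ uniform on the unit sphere of $\R^m$, we use
the standard bound
\begin{equation}\label{eq:sphere}
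 \E|u^\top Au|^2\le C\Phi(A)/m^2 .
\end{equation}

\begin{lemma}[Propagation of traceless observables]\label{lem:lyap}
Let $A$ be an $M\times M$ matrix determined by $\x_1,\dots,\x_{N-M}$. For $z,z'\in\cZ$ put
$\Gamma_k=\cL_k(z)O^\top AO\cL_k(z')^\top$. Then, for $N-M\le k<N$,
\[
 \E\big[\Theta_k\Phi(\Gamma_k)\mid\x_1,\dots,\x_{N-M}\big]\le C\Phi(A).
\]
\end{lemma}

\begin{proof}
Undo the conjugation by $O$. Step $k$ then uses the pair $e=Oe_{k+1}$ and $q=Q^{(M)}e$. Given
the previous pairs, $e$ and $q$ are independent and uniform on the unit spheres of two real
spaces of dimension $m$. The current matrices $\Gamma$ and $S$ depend only on the previous
pairs. In this proof $\E$ is expectation over $(e,q)$, and primes indicate evaluation at
$\bar z'$. Thus the update is $\Gamma^+=L\Gamma L'^*$. The bounds \eqref{eq:basic} hold for
each fixed $e$, at $\bar z'$ as well as at $z$. Write $\Phi=\Phi(\Gamma)$.

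Consider \eqref{eq:frob}. Averaging first over $q$ and then over $e$ bounds the first two
terms by $Cm^{-9/10}m^{-1/2}\|\Gamma\|_F^2$, and the third by $Cm^{-2}\|\Gamma\|_F^2$. For the
fourth, use \eqref{eq:sphere} twice, together with
$|\Tr S'^*\Gamma^*S|\le\sqrt m\|\Gamma\|_F$. This gives the bound $Cm^{-3/2}\Phi$. Hence
\[
 \E\chi\|\Gamma^+\|_F^2\le\|\Gamma\|_F^2+Cm^{-7/5}\Phi .
\]
The increment $\delta$ in \eqref{eq:trace} satisfies $\E\chi|\delta|^2\le C\Phi/m^2$. Replacing
the denominator of $\gamma$ by $1$ changes its mean by $O(m^{-3/2}\Phi^{1/2})$, so
\[
 \E\chi\delta=-\frac{\Tr\Gamma}m\Big(1-\frac{\Tr S'^*S}m\Big)+O(m^{-7/5}\Phi^{1/2}).
\]
The expression in parentheses has nonnegative real part. Therefore
$\E\chi|\Tr\Gamma^+|^2\le|\Tr\Gamma|^2+Cm^{-7/5}\Phi$. Altogether
$\E\chi\Phi(\Gamma^+)\le(1+Cm^{-7/5})\Phi$, and the product of these factors is bounded.
\end{proof}

\begin{proposition}[Special unitary invariance]\label{prop:SU}
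Fix $n\ge2$. Every subsequential limit of the law of $(\widehat U_{N-n}(z))_{z\in\cZ}$ is
invariant under simultaneous right multiplication by $\SU(n)$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:nonreal} at level $M$ and Lemma~\ref{lem:nondeg}, the matrices
$K(z)=(I-U_{N-M}(z))^{-1}$, $z\in\cZ$, exist with probability tending to one. They are
independent of $O$. Let $O_n$ be the $M\times n$ matrix formed by the last $n$ columns of $O$.
By \eqref{eq:F}, $K(z)$ is the compression of $(I-zQ^{(M)})^{-1}$ to $\cV_{N-M}$, and
\begin{equation}\label{eq:compress}
 O_n^\top KO_n=(I-\widehat U_{N-n})^{-1},\qquad
 O_n^\top KO=(I-\widehat U_{N-n})^{-1}\cL_{N-n}.
\end{equation}

\emph{Step 1: we show that, for $z,z'\in\cZ$,}
\begin{equation}\label{eq:cooperon}
 \Phi(K)^{1/2}=O_\P(M),\qquad \Phi(KK'^\top)^{1/2}=o_\P(M^2).
\end{equation}
Let $Y=I-S_{N-M}(z)S_{N-M}(z')^\top$. With probability tending to one,
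$|\Tr Y|\ge M^{3/4}$. In that case $A=I-(M/\Tr Y)Y$ is traceless and $\|A\|_F\le3M^{3/4}$.

In this step let $\ell\ge2$ be any fixed integer, and work at level $\ell$. On
$\{\Theta_{N-\ell}=1\}$, equations \eqref{eq:kernel} and \eqref{eq:F} give
\[
 \cL O^\top YO\cL'^\top=I-\widehat S\widehat S'^\top,
\]
which has operator norm at most $2$. Lemma~\ref{lem:lyap} therefore shows that
$\|\cL\cL'^\top\|_F=O_\P(M^{3/4})$ on this event. By Proposition~\ref{prop:nonreal} for
$\widehat Q$ and Lemma~\ref{lem:nondeg}, $(I-\widehat U_{N-\ell})^{-1}$ is bounded in
probability outside an event of probability $a_\ell+o(1)$. Use \eqref{eq:compress} with $\ell$
in place of $n$, and take the last $2\times2$ corner. Since $\ell$ is arbitrary and
$a_\ell\to0$, we obtain
\[
 O_2^\top KO_2=O_\P(1),\qquad O_2^\top KK'^\top O_2=o_\P(M).
\]
We may write $O_2=\sG(\sG^\top\sG)^{-1/2}$, where $\sG$ is an independent standard Gaussian
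$M\times2$ matrix, and $\sG^\top\sG/M\to I$. For any fixed matrix $B$, the variable
$\|\sG^\top B\sG\|_F^2$ is a Gaussian polynomial of degree four with mean at least $\Phi(B)$.
By hypercontractivity and the Paley--Zygmund inequality, it is at least $\Phi(B)/2$ with
probability at least $c$. Conditioning on $Q^{(M)}$ proves \eqref{eq:cooperon}.

\emph{Step 2: invariance under conjugation.} Since $U_{N-M}$ is unitary, $K+K^*=I$. Hence
$\sH_j=(K(z_j)-I/2)/(iM)$ is Hermitian, and \eqref{eq:cooperon} gives
\[
 \Phi(\sH_j)=O_\P(1),\qquad \Phi(\sH_j\overline{\sH_l})=o_\P(1).
\]
Now write $O_n=\sG(\sG^\top\sG)^{-1/2}$ with $\sG$ of size $M\times n$. By \eqref{eq:compress},
\begin{equation}\label{eq:Kgauss}
 (I-\widehat U_{N-n}(z_j))^{-1}=I/2+i\,\sG^\top\sH_j\sG+o_\P(1).
\end{equation}
Condition on $Q^{(M)}$, and fix Hermitian $n\times n$ matrices $B_j$. Then
$\sum_j\Tr B_j\sG^\top\sH_j\sG$ is a quadratic form in the entries of $\sG$, with Hermitian
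matrix $\cH=\sum_jB_j^\top\otimes\sH_j$. Its cumulant of order $p$ is
\[
 \tfrac12(p-1)!\,\Tr(\cH+\overline{\cH})^p=(p-1)!\,\Tr\cH^p+o_\P(1).
\]
Indeed, each mixed word contains $\cH\overline{\cH}$ after a cyclic shift, and
$\Phi(\cH\overline{\cH})=o_\P(1)$ while $\Phi(\cH)=O_\P(1)$.

The main term is the cumulant of the same Hermitian form in a standard \emph{complex} Gaussian
matrix $\sG_\C$. These cumulants are bounded by $(p-1)!\,\Phi(\cH)^{p/2}$, so subsequential
limits of the conditional laws are determined by their moments. By the Cram\'er--Wold theorem,
$(\sG^\top\sH_j\sG)_j$ and $(\sG_\C^*\sH_j\sG_\C)_j$ have the same subsequential limits in law.
The second family is invariant under simultaneous conjugation by $\UU(n)$. By
\eqref{eq:Kgauss}, so is every limit law of $(\widehat U_{N-n}(z_j))_j$.

\emph{Step 3: generation.} Consider the group of $g\in\UU(n)$ such that right multiplication by
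$g$ preserves a given limit law. It contains $\OO(n)$, because the last $M$ columns of
$\widehat Q$ are a uniformly random completion. It is normal in $\UU(n)$, by Step 2 and the
identity $u\big((u^*Uu)g\big)u^*=U\,ugu^*$. Since $\SU(n)$ is simple modulo its center and
$\mathrm{SO}(n)$ is not central, the group contains $\SU(n)$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\subsection{Two facts about Haar measure}

\begin{lemma}[Fixing the determinant]\label{lem:coset}
Let $U$ be uniformly distributed on a coset $\{\det U=d\}$ of $\SU(n)$ in $\UU(n)$. Then
$\Xi_{U,0}\to\Xi^{\rm sin}$ as $n\to\infty$, uniformly in $d$.
\end{lemma}

\begin{proof}
Let $f$ be smooth and compactly supported, with $0\le f<1$. Put $f_n(\alpha)=f(n\alpha/2\pi)$
for $|\alpha|\le\pi$, and let $\Psi(d)$ be the expectation of $\prod_j(1-f_n(\theta_j))$ on the
coset. This is a continuous function of $d$. By the Heine--Szeg\H o identity, its Fourier
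coefficients are
\[
 \E_{\UU(n)}\Big[(\det U)^\ell\prod_j(1-f_n(\theta_j))\Big]=\det(J_\ell-B_\ell),
\]
where $(J_\ell)_{ab}=\mathbf 1_{a-b=\ell}$ and $(B_\ell)_{ab}=\hat f_n(a-b-\ell)$ for
$1\le a,b\le n$. We have
\[
 \|B_\ell\|_1\le\frac n{2\pi}\int|f_n|\le C,\qquad |\hat f_n(j)|\le Cn^{-1}(1+|j|/n)^{-2}.
\]
The contraction $J_\ell$ has $\min(|\ell|,n)$ zero rows. Bound the determinant by the product
of the norms of these rows of $J_\ell-B_\ell$, times the volume spanned by the other rows. That
volume is at most $e^{\|B_\ell\|_1}$. Thus
\[
 |\det(J_\ell-B_\ell)|\le C\big(Cn^{-1/2}(1+|\ell|/n)^{-2}\big)^{\min(|\ell|,n)} .
\]
The sum over $\ell\neq0$ is $O(n^{-1/2})$. Hence $\Psi(d)$ is uniformly within $O(n^{-1/2})$ of
its value for Haar measure on $\UU(n)$. This proves convergence of the Laplace functionals.
\end{proof}

\begin{lemma}[Small perturbations]\label{lem:perturb}
Let $U$ be uniformly distributed on $\OO(n)$ or on a coset of $\SU(n)$. Fix $s\neq0$ and put
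$u=e^{2\pi is/n}U$. Let $\Delta$ be deterministic, with $I+\Delta$ unitary and
$|\Tr\Delta|+\|\Delta\|_F\le Cn^{-1/10}$. Then, with probability tending to one, $I-u$ and
$I-(I+\Delta)u$ are invertible, and
\[
 \phi((I+\Delta)u)-\phi(u)=o_\P(1).
\]
These statements are uniform in $\Delta$ and in the coset.
\end{lemma}

\begin{proof}
An arc of length $2\pi/n$ contains $O(1)$ eigenvalues in expectation. For a coset this follows
from invariance under multiplication by $n$-th roots of unity. The limiting processes have no
fixed atom away from $0$, so the eigenvalue of $u$ nearest to $1$ is at distance at least
$1/(n\log n)$ with probability tending to one. Hence the eigenvalues $r_a$ of $R=u(I-u)^{-1}$
satisfy $\sum_a|r_a|=O_\P(n\log n)$.

Let $R^{1/2}$ be a normal square root of $R$, and put $Z=R^{1/2}\Delta R^{1/2}$. The law of $U$
is invariant under orthogonal conjugation. We may therefore take its orthonormal eigenvectors
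to be $O\psi_a$, where $O$ is Haar on $\OO(n)$ and independent of the $r_a$ and $\psi_a$.
Splitting into real and imaginary parts, polarizing, and using \eqref{eq:sphere}, we get
\[
 \E_O|(O\psi_a)^*\Delta(O\psi_b)|^2\le C\Phi(\Delta)/n^2 .
\]
Therefore
\[
 \E_O\big(|\Tr Z|+\|Z\|_F\big)\le Cn^{-1}\Phi(\Delta)^{1/2}\sum_a|r_a|=o_\P(1).
\]
For $0\le\alpha\le1$, the matrix $(I+\alpha\Delta)u$ is a convex combination of unitary
matrices, hence a contraction. Moreover,
\[
 \frac{\det(I-(I+\alpha\Delta)u)}{\det(I-u)}=\det(I-\alpha Z)=1+o_\P(1)
\]
uniformly in $\alpha$. Along this path $\phi$ is a continuous branch of the argument of the
numerator, which proves the claim.
\end{proof}

\subsection{Local universality}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to prove convergence in law of the vector of counts in the intervals
$(s_j,s_{j+1}]$, $1\le j<r$, for all choices of nonzero endpoints \cite[Chapter~4]{Kal}.

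\emph{Step 1: replacing the last columns.} Suppose first that $0<\theta<\pi$, and fix $M$. The
conclusions of Propositions~\ref{prop:slow} and~\ref{prop:nonreal} at level $M$ define an
$\sF_{N-M}$-measurable event of high probability, which is common to $Q$ and $Q^{(M)}$. On
this event, the differences $\Lambda_{N-M}(z_j)-\Lambda_{N-M}(z_0)$ are bounded, and the
matrices $S_{N-M}(z_j)$ lie in a compact set of nonreal unitary matrices.

By \eqref{eq:count}, the counts are a function of these data and of $V$. This function is
continuous wherever all the $I-S_{N-M}(z_j)V$ are invertible. By
Proposition~\ref{prop:columns}, $V$ is asymptotically Haar and independent of the data, so
Lemma~\ref{lem:nondeg} gives almost sure continuity in any subsequential limit. It follows
that the total variation distance between the laws of the count vectors of $Q$ and $Q^{(M)}$
is at most $a_M+o(1)$, where $a_M\to0$.

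We can thus choose $M_N\to\infty$ so slowly that this distance tends to zero. The matrices
$Q^{(M_N)}$ and $\widehat Q$ have the same eigenvalues. We work with $\widehat Q$ from now on
and drop the hat. If $\theta\in\{0,\pi\}$, we keep the original matrix $Q$.

\emph{Step 2: the limiting scattering matrices.} Given any subsequence, pass to a further one
along which the law of $(U_{N-n}(z_j))_j$ converges for every $n$. Denote a sample from the
limit by $(U_j)_j$, and write
\[
 U_j=(I+\Delta_j)e^{2\pi is_j/n}U_0 .
\]
The $\Delta_j$ are unchanged by simultaneous right multiplication of the $U_j$.

If $0<\theta<\pi$, Proposition~\ref{prop:SU} shows that, given the $\Delta_j$ and $\det U_0$,
the matrix $U_0$ is uniform on a coset of $\SU(n)$. If $\theta\in\{0,\pi\}$, then $U_0$ is real,
and the limit law is right invariant under $\OO(n)$ by Proposition~\ref{prop:columns}. In this
case, given the $\Delta_j$, the matrix $U_0$ is uniform on $\OO(n)$.

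In both cases the bounds of Proposition~\ref{prop:slow} pass to the limit. By
Lemma~\ref{lem:perturb}, with probability tending to one as $n\to\infty$, the following phases
are defined and satisfy
\begin{equation}\label{eq:phases}
 |\phi(U_j)-\phi(e^{2\pi is_j/n}U_0)|<1/10,\qquad 1\le j\le r .
\end{equation}

\emph{Step 3: comparing the counts.} Condition \eqref{eq:phases} is open. Hence it also holds
for the matrices $U_{N-n}(z_j)$, with probability tending to one as first $N\to\infty$ along
the subsequence and then $n\to\infty$. The counting formula for the $n\times n$ matrix
$U=U_{N-n}(z_0)$ reads
\[
 \Xi_{U^*,0}((s_j,s_{j+1}])=s_{j+1}-s_j
 -\frac1\pi\Big[\phi(e^{2\pi is/n}U)\Big]_{s=s_j}^{s=s_{j+1}} .
\]
Compare this with \eqref{eq:count}, using \eqref{eq:phases} and the bound on $\Lambda_{N-n}$ in
Proposition~\ref{prop:slow}. The two counts differ by less than one. Being integers, they are
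equal.

For fixed large $n$, the counts of $U^*$ converge in law to those of $U_0^*$, which almost
surely has no eigenvalue at an endpoint. As $n\to\infty$, the latter converge to the counts of
$\Xi^{\rm sin}$ by Lemma~\ref{lem:coset}, or to those of $\Xi^{\rm O}$ in the orthogonal case.
The original subsequence was arbitrary, so the theorem follows.
\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Let $n=\lceil N^{\eps/2}\rceil$, and fix $z$ on the unit circle. For $k<N-n$, the variable
$\xi_k(z)$ is a linear form in $q_{k+1}$, with an $\sF_k$-measurable coefficient vector of norm
one. Lemma~\ref{lem:step} below gives, for all $p\ge4$ and $\eps'>0$,
\[
 \|\xi_k\|_{L^p}\le CN^{\eps'}m^{-1/2},\qquad |\E_k\xi_k|+\E_k|\xi_k|^2\le CN^{\eps'}/m .
\]
In particular, the conditional probability that $|\xi_k|>1/2$ is smaller than any power of
$N$. The variables $\mathbf 1_{|\xi_k|\le1/2}\Log(1-\xi_k)$ thus have conditional means
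$O(N^{\eps'}/m)$ and $L^p$ norms $O(N^{\eps'}m^{-1/2})$. By Burkholder's inequality, their sum
has $L^p$ norm at most $CN^{\eps'}\log N$.

Hence $|\Lambda_{N-n}(z)|\le n$ and $\max_{k<N-n}|\xi_k|\le1/2$, outside an event of
probability smaller than any power of $N$. Also $|\phi(U_{N-n})|\le\pi n/2$ throughout the open
disc. A union bound and \eqref{eq:count}, with radial limits, bound the discrepancy by $Cn$ for
all arcs whose endpoints are $N$-th roots of unity. The bound for general arcs follows by
monotonicity.
\end{proof}

\section{The Gram--Schmidt vectors}\label{sec:columns}

We prove Proposition~\ref{prop:columns} and then treat complex columns.

\subsection{One step}

\begin{lemma}\label{lem:step}
Let $\cW$ be a deterministic subspace of dimension $m$, with projection $\Pi$. Let $\x$ be
centered with covariance $\Sigma$, let $q=\Pi\x/\|\Pi\x\|$, and put $a=\Tr\Pi\Sigma$. Suppose
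that, for some $p\ge4$ and $\kappa\ge1$,
\begin{equation}\label{eq:kappa}
 \|\x^\top A\x-\Tr\Sigma A\|_{L^p}\le\kappa\|A\|_F\qquad\text{whenever }A=\Pi A\Pi .
\end{equation}
Then $\P(\|\Pi\x\|^2<a/2)\le(C\kappa)^pm^{-p/2}$ and, for every unit vector $u\in\cW$,
\[
 \|\<u,q\>\|_{L^p}\le C\kappa m^{-1/2},\qquad \|\E q\|\le C\kappa^4m^{-1},\qquad
 \|\E qq^\top-\Pi\Sigma\Pi/a\|_\op\le C\kappa^4m^{-3/2}.
\]
\end{lemma}

\begin{proof}
Put $\zeta=\|\Pi\x\|^2/a-1$. Since $cm\le a\le Cm$, taking $A=\Pi$ and $A=uu^\top$ gives
\[
 \|\zeta\|_{L^p}\le C\kappa m^{-1/2},\qquad \|\<u,\x\>\|_{L^{2p}}\le C\kappa^{1/2}.
\]
Markov's inequality proves the first claim. On $\{\zeta\ge-1/2\}$ we have
$|\<u,q\>|\le(2/a)^{1/2}|\<u,\x\>|$ and
\[
 |\<u,q\>-a^{-1/2}\<u,\x\>|\le Ca^{-1/2}|\<u,\x\>\zeta|,\qquad
 |\<u,q\>^2-a^{-1}\<u,\x\>^2|\le Ca^{-1}\<u,\x\>^2|\zeta| .
\]
On the complement use $|\<u,q\>|\le1$; this event has probability at most $C\kappa^4m^{-2}$.
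The remaining claims follow from the Cauchy--Schwarz inequality, $\E\x=0$, and
$\E\x\x^\top=\Sigma$.
\end{proof}

If $m\ge N^\delta$ for a fixed $\delta>0$, Assumption~\ref{ass:qf} gives \eqref{eq:kappa} for
every $p$, with $\kappa$ at most a constant times an arbitrarily small power of $m$. For smaller
$m$, we first have to remove the factor $N^\eps$.

\subsection{Contraction of tensors}

For a symmetric tensor $T$ of order $p$, write $T(u)=T(u,\dots,u)$. Let $T|_\cW$ be its
restriction to a subspace, and let $\Tr T$ be the tensor obtained by contracting two indices.
Below, $\g$ is a standard Gaussian vector in $\R^N$.

\begin{lemma}[Tensor contraction]\label{lem:tensor}
Fix $p\ge1$ and $\delta>0$. For every deterministic symmetric tensor $T$ of order $p$, and
every $k$ with $m=N-k\ge N^\delta$,
\[
 \E\|T|_{\cW_k}\|_F^2\le C_{p,\delta}\Big(\frac mN\Big)^p\,\E\,T(\Sigma^{-1/2}\g)^2 .
\]
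\end{lemma}

\begin{proof}
The Hermite expansion of $T(\g)$ gives
\begin{equation}\label{eq:hermite}
 \sum_{j\le p/2}\|\Tr^jT\|_F^2\le\E\,T(\g)^2 .
\end{equation}
By Lemma~\ref{lem:step}, the first $k$ columns are linearly independent outside an event of
probability smaller than any power of $N$. By \eqref{eq:hermite}, that event is negligible. On
its complement, $\Sigma^{1/2}\cW_k$ is the normal space of the isotropic vectors
$\Sigma^{-1/2}\x_1,\dots,\Sigma^{-1/2}\x_k$. Since $\Sigma$ is well conditioned, it suffices to
treat $\Sigma=I$.

Fix $0<\eps<\delta/3$. We need two estimates for $q=q_{k+1}$. For $A\succeq0$ on $\cW_k$,
Lemma~\ref{lem:step} gives
\begin{equation}\label{eq:iso}
 \E_k\,q^\top Aq\ge(1-Cm^{-2/5})\Tr A/m .
\end{equation}
For a symmetric bilinear map $B$ on $\cW_k$ with values in a Euclidean space,
\begin{equation}\label{eq:bilinear}
 \E_k\|B(q,q)-\Tr B/m\|^2\le CN^{\eps}\|B\|_F^2/m^2 .
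\end{equation}
To see this, apply Assumption~\ref{ass:qf} to each coordinate of the traceless part of $B$,
and use that $\|\Pi_k\x_{k+1}\|^2\ge m/2$ outside a negligible event.

Let $T_j=\Tr^j(T|_{\cW_k})$, a tensor of order $p-2j$. Put $\lambda=N^{-\delta/3}$ and define
\[
 \Psi_k=\sum_{j\le p/2}\lambda^{2j}\|T_j\|_F^2 .
\]
Since $\Pi_{k+1}=\Pi_k-qq^\top$, the tensor replacing $T_j$ at the next step is the restriction
to $q^\perp$ of
\[
 \sum_{i=0}^j(-1)^i\binom ji\,T_{j-i}(q^{\otimes2i},\cdot)=:\Big(1-\frac jm\Big)T_j+R_j .
\]
For $i=1$, apply \eqref{eq:bilinear} to $T_{j-1}$, whose trace is $T_j$. For $i\ge2$, use
$\|T_{j-i}(q^{\otimes2i},\cdot)\|_F\le\|T_{j-i}(q,q,\cdot)\|_F$ and \eqref{eq:bilinear}. Each
error involves only tensors $T_l$ with $l<j$, so the weights give
\[
 \lambda^{2j}\,\E_k\|R_j\|_F^2\le CN^\eps\lambda^2\Psi_k/m^2 .
\]
Next, apply the Bonferroni inequality to the commuting projections $qq^\top$ acting on the
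separate indices. This gives
\[
 \|T_j|_{q^\perp}\|_F^2\le\|T_j\|_F^2-(p-2j)\|T_j(q,\cdot)\|_F^2+C\|T_j(q,q,\cdot)\|_F^2 ,
\]
where a term is omitted if $T_j$ has too few indices. The middle term contains a nonnegative
quadratic form in $q$ with trace $\|T_j\|_F^2$, so \eqref{eq:iso} applies to it. By
\eqref{eq:bilinear}, the last term, multiplied by $\lambda^{2j}$, has conditional mean at most
$CN^\eps\lambda^{-2}\Psi_k/m^2$. Finally,
\[
 (1-j/m)^2\big(1-(p-2j)/m\big)=1-p/m+O(m^{-2})
\]
for every $j$. Combining these estimates, we obtain
\[
 \E_k\Psi_{k+1}\le\Big(1-\frac pm+\frac{CN^\eps}m\Big(\lambda+m^{-2/5}+\frac1{\lambda^2m}\Big)\Big)\Psi_k
 \le\Big(1-\frac pm+\frac{CN^{\eps-\delta/3}}m\Big)\Psi_k .
\]
The errors sum to $o(1)$ over $N^\delta\le m\le N$. Hence $\E\Psi_k\le C(m/N)^p\Psi_0$, and
\eqref{eq:hermite} completes the proof.
\end{proof}

\subsection{Admissibility and the last columns}

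\begin{proof}[Proof of Proposition~\ref{prop:columns}]
\emph{Step 1: Gaussian moments.} Fix $p_0\ge8$. Put $\delta=1/(10p_0+10)$,
$n=\lceil N^\delta\rceil$, and $\cW=\cW_{N-n}$. For $i>N-n$ and $p\le p_0$, let
\[
 T^{i,p}=\E\,\x_i^{\otimes p}-\E(\Sigma^{1/2}\g)^{\otimes p}.
\]
Let $\y,\y'$ be copies of $\Sigma^{-1/2}\x_i$ and let $\g',\g''$ be copies of $\g$, all
independent. With $\psi(a,b)=\E\<a,\g\>^p\<b,\g\>^p$,
\[
 \E\,T^{i,p}(\Sigma^{-1/2}\g)^2=\E\big[\psi(\y,\y')-2\psi(\y,\g')+\psi(\g',\g'')\big].
\]
By Wick's formula, $\psi$ is a homogeneous polynomial of degree $p$ in
$(\|a\|^2,\|b\|^2,\<a,b\>)$. For each of the three pairs, this triple equals $(N,N,0)$ up to an
error $O(N^{3/5})$ in every fixed $L^\ell$, by Assumption~\ref{ass:qf}. The leading terms cancel,
and the expectation is $O(N^{p-2/5})$. Lemma~\ref{lem:tensor} gives
$\E\|T^{i,p}|_\cW\|_F^2\le Cn^pN^{-2/5}$. By a union bound, with probability $1-O(N^{-1/10})$,
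\begin{equation}\label{eq:moments}
 \|T^{i,p}|_\cW\|_F\le N^{-1/10}\qquad\text{for all }i>N-n,\ p\le p_0 .
\end{equation}

\emph{Step 2: condition (A1).} Take $p_0=8$. On the event \eqref{eq:moments}, let $i>N-n$ and
let $A$ be supported on $\cW$. Expand $\E(\x_i^\top A\x_i-\Tr\Sigma A)^4$ in moment tensors, and
use $|\Tr\Sigma A|\le C\sqrt n\|A\|_F$. The result differs from its Gaussian value by at most
$Cn^2N^{-1/10}\|A\|_F^4\le C\|A\|_F^4$. Thus \eqref{eq:kappa} holds with $p=4$ and $\kappa=C$ at
the last $n$ steps. At the earlier steps it holds with $\kappa=Cm^{1/40}$, by
Assumption~\ref{ass:qf}. Lemma~\ref{lem:step} now shows that all steps are good. It also gives
\begin{equation}\label{eq:Hk}
 \|H_k-\Pi_k\Sigma\Pi_k/\Tr\Pi_k\Sigma\|_\op\le Cm^{-7/5}.
\end{equation}

\emph{Step 3: condition (A2).} Let $b=N^{-1}\Tr\Sigma^{-1}$ and $T=I-b\Sigma$. Then
$T(\Sigma^{-1/2}\g)=\g^\top(\Sigma^{-1}-bI)\g$ has mean zero and variance $O(N)$. By
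Lemma~\ref{lem:tensor},
\begin{equation}\label{eq:scalar}
 \E\|T|_{\cW_k}\|_F^2\le Cm^2/N\qquad\text{for }m\ge N^\delta .
\end{equation}
The traceless part of $\Sigma|_{\cW_k}$ is $-1/b$ times that of $T|_{\cW_k}$. On the event
\eqref{eq:moments}, equation \eqref{eq:Hk} therefore gives
\[
 \sigma_k\le Cm^{-1/2}\|T|_{\cW_k}\|_F+Cm^{-2/5}.
\]
The norm $\|T|_{\cW_k}\|_F$ is nonincreasing in $k$. Apply Markov's inequality and
\eqref{eq:scalar} at dyadic levels between $n$ and $2\mu N$. The failure probabilities sum to
at most $C_\eps\mu$. The levels below $n$ are controlled by the value at level $n$, whose second
moment is $O(n^2/N)=o(1)$. This proves (A2).

\emph{Step 4: the last $M$ columns.} Given $\sF_{N-M}$, the vectors $\sqrt b\,B^\top\x_i\in\R^M$,
$i>N-M$, are independent. By \eqref{eq:scalar} at level $n$, their covariance $bB^\top\Sigma B$
tends to $I$ in probability. Since $p_0$ in Step 1 is arbitrary, all their conditional moments
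converge in probability to those of a standard Gaussian vector. Their joint conditional law
thus converges to that of a standard Gaussian $M\times M$ matrix. When these vectors are
linearly independent, $V$ is their Gram--Schmidt matrix. The Gram--Schmidt map is continuous on
invertible matrices, and it sends the Gaussian law to Haar measure.
\end{proof}

\subsection{Complex columns}\label{sec:complex}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Regard $\C^N$ as $\R^{2N}$. Lemma~\ref{lem:step} applies to $\cW_k$ as a real space of dimension
$2m$. With $H_k=\E_kqq^*$, it controls complex linear forms through their real and imaginary
parts.

In Lemma~\ref{lem:tensor}, the reduction to the isotropic case is unchanged because
$\Sigma^{1/2}$ is complex linear. Each step now removes the two real directions $q$ and $iq$.
Both satisfy \eqref{eq:iso} and \eqref{eq:bilinear} with $2m$ in place of $m$. Each first-order
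term therefore appears twice with coefficient $1/(2m)$, and the contraction factor is again
$1-p/m$. The only new term is $T_j(q,iq,\cdot)$ in the Bonferroni inequality. It is a quadratic
form in $q$ with zero trace, since $T_j$ is symmetric and multiplication by $i$ is
antisymmetric. So \eqref{eq:bilinear} bounds it in the same way as the other second-order terms.

The proof of Proposition~\ref{prop:columns} now gives (A1). It also shows that the last $M$
projected columns are, up to a scalar, asymptotically standard complex Gaussian vectors. Hence
$V$ is asymptotically Haar on $\UU(M)$ and independent of $\sF_{N-M}$.

Lemmas~\ref{lem:schur} and~\ref{lem:increments}, Section~\ref{sec:slow}, and the proof of
Theorem~\ref{thm:rigidity} do not use that $Q$ is real. Every limit law of $(U_{N-n}(z_j))_j$ is
already right invariant under $\UU(n)$, so Sections~\ref{sec:nonreal} and~\ref{sec:SU} are not
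needed. Steps 2 and 3 of the proof of Theorem~\ref{thm:main} apply directly to $Q$ and give
$\Xi_{Q^*,\theta}\to\Xi^{\rm sin}$ for every $\theta$. The sine process is invariant under
reflection, so the same holds for $Q$.
\end{proof}

\begin{thebibliography}{BHNY08}

\bibitem[Ada15]{Ada} R.~Adamczak, \emph{A note on the Hanson--Wright inequality for random
vectors with dependencies}, Electron. Commun. Probab. \textbf{20} (2015).

\bibitem[AL22]{AL} A.~Adhikari and B.~Landon, \emph{Local law and rigidity for unitary
Brownian motion}, arXiv:2202.06714.

\bibitem[BX25]{BX} Z.~Bao and X.~Xu, \emph{Extreme eigenvalues of log-concave ensemble}, Ann.
Inst. Henri Poincar\'e Probab. Stat. \textbf{61} (2025).

\bibitem[Bog92]{Bog} E.~B.~Bogomolny, \emph{Semiclassical quantization of multidimensional
systems}, Nonlinearity \textbf{5} (1992).

\bibitem[BHNY08]{BHNY} P.~Bourgade, C.~Hughes, A.~Nikeghbali, and M.~Yor, \emph{The
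characteristic polynomial of a random unitary matrix: a probabilistic approach}, Duke Math. J.
\textbf{145} (2008).

\bibitem[BNN13]{BNN} P.~Bourgade, J.~Najnudel, and A.~Nikeghbali, \emph{A unitary extension of
virtual permutations}, Int. Math. Res. Not. (2013).

\bibitem[DF84]{DF} P.~Diaconis and D.~Freedman, \emph{Asymptotics of graphical projection
pursuit}, Ann. Statist. \textbf{12} (1984).

\bibitem[DS92]{DS} E.~Doron and U.~Smilansky, \emph{Semiclassical quantization of chaotic
billiards: a scattering theory approach}, Nonlinearity \textbf{5} (1992).

\bibitem[ER05]{ER} A.~Edelman and N.~R.~Rao, \emph{Random matrix theory}, Acta Numer.
\textbf{14} (2005).

\bibitem[EY17]{EY} L.~Erd\H{o}s and H.-T.~Yau, \emph{A dynamical approach to random matrix
theory}, Amer. Math. Soc., 2017.

\bibitem[FMPW26]{FMPW} Z.~Fan, R.~Ma, E.~Paquette, and Z.~Wang, \emph{Anisotropic local law for
non-separable sample covariance matrices}, arXiv:2602.17960.

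\bibitem[Jia06]{Jia} T.~Jiang, \emph{How many entries of a typical orthogonal matrix can be
approximated by independent normals?}, Ann. Probab. \textbf{34} (2006).

\bibitem[Kal17]{Kal} O.~Kallenberg, \emph{Random measures, theory and applications}, Springer,
2017.

\bibitem[Kat66]{Kat} T.~Kato, \emph{Wave operators and similarity for some non-selfadjoint
operators}, Math. Ann. \textbf{162} (1966).

\bibitem[KS99]{KS} N.~Katz and P.~Sarnak, \emph{Random matrices, Frobenius eigenvalues, and
monodromy}, Amer. Math. Soc., 1999.

\bibitem[KN04]{KN} R.~Killip and I.~Nenciu, \emph{Matrix models for circular ensembles}, Int.
Math. Res. Not. (2004).

\bibitem[MM26]{MM} R.~Ma and T.~Misiakiewicz, \emph{The anisotropic local law for sample
covariance matrices under quadratic-form concentration}, arXiv:2609.09440.

\bibitem[Mec19]{Mec} E.~Meckes, \emph{The random matrix theory of the classical compact
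groups}, Cambridge Univ. Press, 2019.

\bibitem[Mez07]{Mez} F.~Mezzadri, \emph{How to generate random matrices from the classical
compact groups}, Notices Amer. Math. Soc. \textbf{54} (2007).

\bibitem[NV16]{NV} H.~H.~Nguyen and V.~H.~Vu, \emph{Normal vector of a random hyperplane},
arXiv:1604.04897.

\bibitem[Pop08]{Pop} M.~Poplavskyi, \emph{Bulk universality for unitary matrix models},
arXiv:0804.3165.

\bibitem[Ste80]{Ste} G.~W.~Stewart, \emph{The efficient generation of random orthogonal
matrices with an application to condition estimators}, SIAM J. Numer. Anal. \textbf{17} (1980).

\bibitem[SNF70]{SNF} B.~Sz.-Nagy and C.~Foia\c{s}, \emph{Harmonic analysis of operators on
Hilbert space}, North-Holland, 1970.

\bibitem[TV10]{TV10} T.~Tao and V.~Vu, \emph{Random matrices: the distribution of the smallest
singular values}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem[TV11]{TV11} T.~Tao and V.~Vu, \emph{Random matrices: universality of local eigenvalue
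statistics}, Acta Math. \textbf{206} (2011).

\end{thebibliography}

\end{document}
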